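\documentclass{amsart}

\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\br}{\overline}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\GG}{\mathcal G}
\newcommand{\db}{\bar\partial}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\id}{\mathrm{id}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\numberwithin{theorem}{section}

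\begin{document}
\title{Non-removability and area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact set in the plane is non-removable for conformal maps if and only if some homeomorphism of the plane, conformal off the set, maps it onto a set of positive area. We also prove that every compact set with empty interior is mapped onto a set of area zero by such a homeomorphism, which answers a question of Bishop. More precisely, we show that the areas of the normalized images fill an interval, and we identify its endpoints. As a corollary, a Jordan curve is determined by its conformal welding if and only if it is removable.
\end{abstract}
\maketitle

\section{Introduction}

Ntalampekos \cite{Nta21} proved that every Sierpi\'nski carpet is non-removable for conformal maps. He showed that a homeomorphism, conformal off the carpet, can take it to any other carpet, and in particular both to one of area zero and to one of positive area. Very recently he proved that a compact planar set is conformally removable if and only if it is removable for continuous $W^{1,2}$ functions, and if and only if it is countably negligible for extremal distances \cite[Theorem 1.5]{Nta26}. The totally disconnected case of the first equivalence, on which that theorem relies, is due to OpenAI \cite[Theorem 5.1]{OAI}. These criteria tell us when exceptional homeomorphisms exist, but not what they do to the set. In this paper we show that the change of area found for carpets occurs for \textit{every} non-removable set with empty interior.

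\begin{theorem}\label{theorem:positive}
A compact set $K\subset\C$ is non-removable for conformal maps if and only if there exists a homeomorphism $f\colon\C\to\C$, conformal on $\C\setminus K$, such that $f(K)$ has positive area.
\end{theorem}

\begin{theorem}\label{theorem:zero}
For every compact set $K\subset\C$ with empty interior there exists a homeomorphism $f\colon\C\to\C$, conformal on $\C\setminus K$, such that $f(K)$ has area zero.
\end{theorem}

In both theorems $f$ can be taken uniformly as close to the identity as we wish. Theorem \ref{theorem:positive} had been conjectured, and was proved for flexible curves by Rodriguez \cite{Rod26}; see \cite{Bis94,Bis20} for the background. Theorem \ref{theorem:zero} answers a question of Bishop \cite[Question 3]{Bis94}. Its conclusion was known for a suitable subset of $K$, by Kaufman and Wu \cite[Theorem 3]{KW96}, and for a suitable superset of $K$, by Ntalampekos \cite[Proposition 1.4]{Nta21}. It cannot be improved to a bound below $2$ for the Hausdorff dimension, since there are removable sets of dimension $2$ \cite{Dri19}.

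To state the quantitative result we need some definitions. We write $|A|$ for the area of a set $A$.

\begin{definition}
Let $K\subset\C$ be compact. We denote by $\HH(K)$ the family of homeomorphisms $f\colon\C\to\C$ that are conformal on $\C\setminus K$ and satisfy $f(z)=z+O(1/z)$ at $\infty$. The set $K$ is \textit{removable} (for conformal maps) if $\HH(K)=\{\id\}$; equivalently, if all homeomorphisms of $\widehat\C$ that are conformal off $K$ are M\"obius. We set
\[
M(K)=\sup_h|h'(\infty)|,\qquad\text{where } h'(\infty)=\lim_{z\to\infty}zh(z),
\]
and $h$ ranges over the \textit{continuous} functions $h\colon\widehat\C\to\C$ that are holomorphic off $K$ and satisfy $h(\infty)=0$ and $\int_{\C\setminus K}|h'|^2\le\pi$.
\end{definition}

Our main result determines the possible areas.

\begin{theorem}\label{theorem:main}
For every compact set $K\subset\C$ we have
\[
\sup\{|f(K)|:f\in\HH(K)\}=\pi M(K)^2 .
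\]
If $K$ has empty interior, then the set $\{|f(K)|:f\in\HH(K)\}$ is an interval that contains $0$.
\end{theorem}

The model for this formula is a theorem of Ahlfors and Beurling \cite{AB50}, in which neither $f$ nor $h$ is required to extend continuously to $K$. There the extremal map is the average of the horizontal and the vertical slit map; see also Schiffer \cite{Sch43}. That map may blow up points of $K$ to continua, and the main task here is to prevent this without losing area. We do not address the question of when the supremum is attained.

Recall that the \textit{welding} of a Jordan curve $\Gamma$ is the circle homeomorphism $\phi_-^{-1}\circ\phi_+$, where $\phi_+$ and $\phi_-$ are conformal maps from the two sides of the unit circle onto the two sides of $\Gamma$. A removable curve is determined by its welding up to M\"obius maps. The converse is a well-known problem, since an exceptional homeomorphism might map $\Gamma$ onto a M\"obius image of itself; see Younsi \cite{You18}, and \cite{Rod26} for flexible curves. The area rules this out.

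\begin{corollary}\label{corollary:welding}
A Jordan curve is determined by its welding, up to M\"obius maps, if and only if it is removable. The welding of a non-removable curve is shared by a curve of area zero and a curve of positive area.
\end{corollary}

We also record a purely topological criterion. It applies to carpets, and to all sets containing a homeomorphic copy of the product of a Cantor set with an interval, whose non-removability was conjectured in \cite{Nta21}.

\begin{corollary}\label{corollary:continua}
If a compact set $K\subset\C$ contains uncountably many pairwise disjoint non-degenerate continua, then $|f(K)|>0$ for some $f\in\HH(K)$, and $K$ is non-removable.
\end{corollary}

Here the new assertion is the one about area, since non-removability can also be derived from \cite[Theorem 1.5]{Nta26}. Our proofs do not use the results of \cite{Nta26,OAI}. Along the way we obtain another proof that removable sets are removable for continuous $W^{1,2}$ functions, without uniformization by circle domains; see Proposition \ref{prop:sobolev}.

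\section{Proof of Theorem \ref{theorem:zero}}\label{section:zero}

Integrals are taken with respect to area unless otherwise indicated. We identify vectors in $\R^2$ with complex numbers, so $\nabla w=w_x+iw_y$ for real $w$, and $X\cdot Y=\re(\br XY)$.

We use the following standard facts; see \cite[Chapters 2--5]{AIM09}. For a bounded function $\omega$ with compact support, the Cauchy transform $\mathcal C\omega=\frac1{\pi z}*\omega$ is continuous, $\db\,\mathcal C\omega=\omega$, and $\partial\,\mathcal C\omega=\mathcal B\omega$, where the Beurling transform $\mathcal B$ is an isometry of $L^2$. If $\mu$ has compact support and $\|\mu\|_\infty<1$, then the \textit{principal solution} of $\db\phi=\mu\,\partial\phi$ is the quasiconformal map
\begin{equation}\label{eq:principal}
\phi=\id+\mathcal C\omega,\qquad \omega=(I-\mu\mathcal B)^{-1}\mu .
\end{equation}
If $\|\mu\|_\infty\le1/2$, then $\|\omega\|_q\le C\|\mu\|_q$ for $q=2$ and for some absolute $q>2$. By the Sto\"ilow factorization, a quasiregular map of $\C$ that is holomorphic near $\infty$, with a simple pole there, is a quasiconformal homeomorphism. Finally, the area theorem gives
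\begin{equation}\label{eq:bound}
\|f-\id\|_\infty\le Cr\quad\text{if $f\in\HH(K)$ and $K$ lies in a disk of radius $r$.}
\end{equation}

The first lemma says that a hole, however small, can be inflated to a definite size. Deformation by a large scalar conductivity is also used, for a different purpose, in \cite[Section 4]{OAI}.

\begin{lemma}\label{lemma:inflate}
There is an absolute constant $c_0>0$ with the following property. For every compact set $Z\subset\br\D\setminus\{0\}$ there exists a quasiconformal homeomorphism $G$ of $\C$, conformal off $Z$, such that $G(0)=0$, $G(z)=z+O(1)$ at $\infty$, and $|G(\D\setminus Z)|\ge c_0$.
\end{lemma}

\begin{proof}
Fix a smooth function $u^0$ on $\C\setminus\{0\}$ that vanishes near $Z$ and equals $\log|z|$ near $0$ and near $\infty$. Then $\psi=\Delta u^0$ has compact support in $\C\setminus\{0\}$ and $\int\psi=0$. For $k\ge1$ put $\sigma_k=1+(k-1)\chi_Z$ and
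\[
m(k)=\max\Bigl\{2\int\psi\varphi-\int\sigma_k|\nabla\varphi|^2:\ \varphi\in W^{1,2}_\loc(\C),\ \nabla\varphi\in L^2\Bigr\}.
\]
By the Poincar\'e inequality and the Riesz representation theorem, the maximum is attained by a function $\varphi_k$. The function $m$ is non-negative and non-increasing, and $m(k/2)\ge m(k)+\frac k2\int_Z|\nabla\varphi_k|^2$ for $k\geq2$. Hence
\begin{equation}\label{eq:penalty}
k\int_Z|\nabla\varphi_k|^2\to0\quad\text{as }k\to\infty .
\end{equation}

The function $u=u^0+\varphi_k$ solves $\operatorname{div}(\sigma_k\nabla u)=0$ in $\C\setminus\{0\}$, and $u-\log|z|$ is harmonic at $0$ and at $\infty$. Thus there is a multivalued function $v$, with period $2\pi$, such that $\nabla v=i\sigma_k\nabla u$. The map $u+iv$ is locally $k$-quasiregular and is holomorphic off $Z$. So $G=e^{u+iv}$ is a single-valued quasiregular map of $\C$, holomorphic off $Z$, with a zero at $0$ and a simple pole at $\infty$. It is therefore a quasiconformal homeomorphism. After adding constants to $u$ and $v$ we have $G(z)=z+O(1)$.

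Put $\rho=|G|$. The Jacobian of $G$ equals $\sigma_k\rho^2|\nabla u|^2=\sigma_k|\nabla\rho|^2$. Since $G$ is univalent and omits $0$ outside $\br\D$, the area theorem gives
\begin{equation}\label{eq:G}
|G(z)-z|\le C\quad\text{for all }z\in\C,
\end{equation}
with $C$ absolute. As $\nabla u=\nabla\varphi_k$ on $Z$, we see from \eqref{eq:penalty} that $|G(Z)|\to0$ as $k\to\infty$.

It remains to bound $\alpha=|G(\D)|$ from below by an absolute constant. We have $\int_\D|\nabla\rho|^2\le\alpha$, so $\int_\D|\nabla\rho|\le\sqrt{\pi\alpha}$. Choose $s\in(1/2,1)$ such that $\rho$ is absolutely continuous on $\{|z|=s\}$, with variation at most $2\sqrt{\pi\alpha}$. The minimum of $\rho$ on this circle is at most $\sqrt{\alpha/\pi}$, because $G(\D)$ contains the disk about $0$ whose radius is that minimum. Thus $\rho\le C\sqrt\alpha$ on this circle. Integrating along radii, we find that the mean of $\rho$ over $\partial\D$ is at most $C'\sqrt\alpha$. On the other hand, the mean of $G(z)/z$ over $\partial\D$ equals $1$. Hence $C'\sqrt\alpha\ge1$.
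\end{proof}

\begin{lemma}\label{lemma:reduce}
There is an absolute constant $c\in(0,1)$ with the following property. If $K\subset\C$ is compact with empty interior and $\varepsilon>0$, then there exists a quasiconformal map $f\in\HH(K)$ with $\|f-\id\|_\infty<\varepsilon$ and $|f(K)|\le(1-c)|K|$.
\end{lemma}

\begin{proof}
We may assume that $|K|>0$ and $\varepsilon<1$. First we localize the map $G$ of Lemma \ref{lemma:inflate}. Let $\chi$ be a smooth function with $0\leq\chi\leq1$ that equals $1$ on $B(0,L/2)$, is supported in $B(0,L)$, and satisfies $|\nabla\chi|\le4/L$. Put $\widetilde G=\id+\chi\,(G-\id)$. By \eqref{eq:G} and the Cauchy estimates, we can fix an absolute constant $L\geq 8$ so that $\|D\widetilde G-I\|\le1/4$ outside $B(0,L/2)$. Then $\widetilde G$ is quasiregular and equals the identity outside $B(0,L)$. So it is a quasiconformal homeomorphism that preserves $B(0,L)$.

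Let $\eta\in(0,1/2)$. Consider the disks $D$ of diameter less than $\varepsilon/2$ whose center is not in $K$ and which satisfy $|D\setminus K|\le\eta|D|$. Since $K$ has empty interior, they form a Vitali cover of the set of density points of $K$. Hence we can select finitely many of them, $D_j=B(z_j,Lr_j)$, with disjoint closures and
\[
|K|/2\le\sum_j|D_j|\le2|K| .
\]
For each $j$, let $\widetilde G_j$ be the map constructed above for $Z=\br\D\cap r_j^{-1}(K-z_j)$. Define $g(z)=z_j+r_j\widetilde G_j((z-z_j)/r_j)$ in $D_j$, and $g(z)=z$ outside these disks. Then $g$ is quasiconformal and $\|g-\id\|_\infty\le\varepsilon/2$. With $c_1=c_0/(\pi L^2)$ we have $|g(D_j\setminus K)|\ge c_1|D_j|$. Therefore, if $\eta\le c_1/2$,
\[
|g(K)|\le|K|-(c_1-\eta)\sum_j|D_j|\le(1-c_1/4)|K| .
\]

On $\C\setminus K$ the Beltrami coefficient of $g$ vanishes a.e., except on the set $A=\bigcup_j\bigl(D_j\setminus\frac12D_j\bigr)\setminus K$. On $A$ its modulus is at most $1/3$ and the Jacobian of $g$ is at most $2$. In particular, $|g(A)|\le4\eta|K|$. Let $\mu$ be the Beltrami coefficient of $g^{-1}$ on $g(A)$, extended by zero, and let $\phi$ be the principal solution for $\mu$. Then $f=\phi\circ g$ is quasiconformal and belongs to $\HH(K)$. The support of $\mu$ lies in a disk independent of $\eta$, so \eqref{eq:principal} shows that $\|\phi-\id\|_\infty\to0$ and $\|D\phi-I\|_2\to0$ as $\eta\to0$. Hence $|f(K)|\le|g(K)|+o(1)$. For small $\eta$ we obtain the conclusion with $c=c_1/8$.
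\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:zero}]
The space $\HH(K)$ is complete in the metric
\[
\|f_1-f_2\|_\infty+\|f_1^{-1}-f_2^{-1}\|_\infty .
\]
For each $n$ the set $\{f\in\HH(K):|f(K)|<1/n\}$ is open, by the outer regularity of area. It is also dense. Indeed, given $f\in\HH(K)$, finitely many applications of Lemma \ref{lemma:reduce} give a quasiconformal map $\phi\in\HH(f(K))$, as close to the identity as we wish, with $|\phi(f(K))|<1/n$. Since $f^{-1}$ is uniformly continuous, $\phi\circ f$ is close to $f$ in $\HH(K)$. By Baire's theorem, the maps with $|f(K)|=0$ form a dense $G_\delta$ subset of $\HH(K)$.
\end{proof}

\section{Proof of Theorem \ref{theorem:main}}\label{section:main}

For a compact set $K$ with $|K|=0$, let $\DD(K)$ be the space of continuous, compactly supported functions $w\colon\C\to\R$ whose restriction to $\C\setminus K$ lies in $W^{1,2}(\C\setminus K)$. Derivatives of such functions are always taken \textit{off} $K$ and regarded as elements of $L^2(\C)$. Let $\GG(K)$ be the closure of $\{\nabla w:w\in\DD(K)\}$ in the real Hilbert space $L^2(\C;\R^2)$. Note that if $w\in\DD(K)$ and $K'$ is a compact set of area zero containing $K\cap\supp w$, then $w\in\DD(K')$.

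We first pass to totally disconnected sets. The next lemma is a variant of \cite[Theorem 1.3]{Nta26}, in the form of approximation in norm that we need.

\begin{lemma}\label{lemma:dust}
Let $|K|=0$, $w\in\DD(K)$, and $\varepsilon\in(0,1)$. There exist a totally disconnected compact set $E\subset K$ and $\widetilde w\in\DD(E)$ such that $\|\nabla\widetilde w-\nabla w\|_2<\varepsilon$ and $\widetilde w=w$ outside the $1$-neighborhood of $K$.
\end{lemma}

\begin{proof}
Choose smooth functions $\eta_1,\dots,\eta_m\ge0$, with supports of diameter less than $\varepsilon$, whose sum equals $1$ on a neighborhood $O$ of $K$. Since $|K|=0$, there is $\chi\in C_c^\infty(O)$, supported in the $1$-neighborhood of $K$, with $0\le\chi\le1$, $\chi=1$ near $K$, and $2m\|\chi\nabla w\|_2<\varepsilon/2$. For $\lambda>0$ and $1\le k\le m$ put
\[
A_k=\lambda\Bigl(\mathbb Z+\Bigl[\frac{2k-2}{2m},\frac{2k-1}{2m}\Bigr]\Bigr),\qquad\psi_k(t)=2m\int_0^t\chi_{A_k}(s)\,ds .
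\]
The closed sets $A_k\subset\R$ are pairwise disjoint, $\psi_k$ is locally constant off $A_k$, and $|\psi_k(t)-t|\le\lambda$. Define
\[
w_1=w+\chi\sum_k\eta_k\,(\psi_k(w)-w),\qquad K_1=\bigcup_k\bigl(K\cap\supp\eta_k\cap w^{-1}(A_k)\bigr).
\]
Then $K_1$ is a finite disjoint union of compact sets of diameter less than $\varepsilon$. Near $K$ we have $w_1=\sum_k\eta_k\psi_k(w)$, so $w_1$ is smooth near each point of $K\setminus K_1$. Moreover, $|w_1-w|\le\lambda$ and
\[
|\nabla w_1-\nabla w|\le2m\chi|\nabla w|+\lambda\sum_k|\nabla(\chi\eta_k)|\quad\text{a.e.}
\]
Thus $w_1\in\DD(K_1)$, and $\|w_1-w\|_\infty+\|\nabla w_1-\nabla w\|_2<\varepsilon$ if $\lambda$ is small.

We apply this construction repeatedly, with $\varepsilon2^{-n}$ in place of $\varepsilon$ at step $n\geq1$. We obtain compact sets $K\supset K_1\supset K_2\supset\dots$ and functions $w_n\in\DD(K_n)$ that converge uniformly to a function $\widetilde w$, while their gradients converge in $L^2$. The set $E=\bigcap_nK_n$ is totally disconnected. Each compact subset of $\C\setminus E$ misses $K_n$ for large $n$, so $\widetilde w\in\DD(E)$ and $\nabla\widetilde w=\lim\nabla w_n$.
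\end{proof}

From now until the end of the proof of Proposition \ref{prop:area}, $E$ is a totally disconnected compact set with $|E|=0$, contained in a fixed open disk $B_0$, and $\Omega=\C\setminus E$. We recall some plane topology; compare \cite[Section 2]{OAI}. The set $E$ does not separate any domain. Call a bounded Jordan region $U$ \textit{admissible} if $\partial U\subset\Omega$. Then $E$ can be covered by finitely many admissible regions with disjoint closures and arbitrarily small diameters.

Let $f$ be univalent on $\Omega$, with $f(z)=az+O(1/z)$ and $a\ne0$. If $U$ is admissible, then $f$ maps $U\setminus E$ to the inside of $f(\partial U)$, and $\Omega\setminus\br U$ to the outside. Hence the oscillation of $f$ at a point $p$ is
\begin{equation}\label{eq:osc}
\ell_f(p)\coloneqq\lim_{r\to0}\diam f(B(p,r)\setminus E)=\inf\{\diam f(\partial U):U\ni p\text{ admissible}\}.
\end{equation}
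We have the following consequences.
\begin{enumerate}[(F1)]
\item The function $\ell_f$ is upper semicontinuous and vanishes on $\Omega$. By \eqref{eq:osc} and the compactness of $E$, the condition $\max\ell_f<\varepsilon$ is open under locally uniform convergence of such maps on $\Omega$.
\item The inverse of $f$ extends to a continuous proper map $g\colon\C\to\C$ with $g^{-1}(E)=\C\setminus f(\Omega)$. For $p\in E$, the fiber $g^{-1}(p)$ is the intersection of the closed regions bounded by the curves $f(\partial U)$, with $U\ni p$ admissible. It is a continuum of diameter $\ell_f(p)$. In particular, if $\ell_f\equiv0$, then $f$ extends to a homeomorphism of $\C$.
\item By the area theorem, $|f(z)-az|\le C|a|$ on $\Omega$, where $C$ depends only on $B_0$.
\end{enumerate}
For (F2), one uses a nested sequence of covers as above, and the fact that $f$ maps the common exterior of the regions $U$ of a cover onto the common exterior of the curves $f(\partial U)$.

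\begin{lemma}\label{lemma:test}
Let $u\in W^{1,2}_\loc(\Omega)$ and $\beta\in W^{1,2}_\loc(\C)$ be real, with $\nabla u-\br a\in\GG(E)$ for some $a\in\C$. Let $\psi\in C^1(\R^2)$ be bounded, with bounded gradient, and let $w\in\DD(E)$. Then $\nabla(\psi(u,\beta)w)$ is an $L^2$-limit of gradients of functions in $\DD(E)$ that are supported in $\supp w$.
\end{lemma}

\begin{proof}
Choose $w_n\in\DD(E)$ with $\nabla w_n\to\nabla u-\br a$ in $L^2$. Since $\Omega$ is connected, the Poincar\'e inequality provides constants $c_n$ such that $u_n=\re(az)+w_n+c_n$ converges to $u$ in $W^{1,2}_\loc(\Omega)$. Let $\beta_n$ be mollifications of $\beta$. Along a subsequence, $(u_n,\beta_n)\to(u,\beta)$ a.e. The functions $\psi(u_n,\beta_n)w$ have the required properties, by the chain rule and dominated convergence.
\end{proof}

Next we construct slit maps by the Dirichlet principle, in the classical manner of Hilbert and Courant \cite{Cou50}, but with only continuous competitors. Fix $\chi_0\in C_c^\infty(\C)$ equal to $1$ on $B_0$. For $a\in\C$ put $V_a=-i\nabla(\chi_0\im(az))$. This is a divergence-free field with compact support that equals $\br a$ on $B_0$. Let $\Pi_E$ be the orthogonal projection onto $\GG(E)$.

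\begin{lemma}\label{lemma:slit}
For each $a\in\C$ there is a unique holomorphic function $f_a^E=u+iv$ on $\Omega$ such that $f_a^E(z)=az+O(1/z)$,
\begin{equation}\label{eq:slit}
\nabla u-\br a\in\GG(E),\qquad\text{and}\qquad\int\nabla u\cdot\nabla w=0\quad\text{for all }w\in\DD(E).
\end{equation}
It depends $\R$-linearly on $a$ and has the following properties.
\begin{enumerate}[\upshape(a)]
\item $\nabla u=\br a-\Pi_EV_a$. In particular, $\|(f_a^E)'-a\|_2\le\|V_a\|_2$.
\item If $a\ne0$, then $f_a^E$ is univalent.
\item $v$ extends to a continuous function in $W^{1,2}_\loc(\C)$, with a modulus of continuity that depends only on $a$ and $B_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The field $\br a-V_a$ is smooth, divergence-free, and zero near $E$, so it is orthogonal to $\nabla w$ for all $w\in\DD(E)$. Hence $X=\br a-\Pi_EV_a$ is the unique field that satisfies the two conditions imposed on $\nabla u$ in \eqref{eq:slit}. As in the proof of Lemma \ref{lemma:test}, $X=\nabla u$ for some $u\in W^{1,2}_\loc(\Omega)$. Since $C_c^\infty(\C)\subset\DD(E)$, the field $X$ is divergence-free in all of $\C$, so $iX=\nabla v$ for some $v\in W^{1,2}_\loc(\C)$. Then $f=u+iv$ is holomorphic on $\Omega$ and $f'-a=\br X-a\in L^2$. With the right additive constant, $f(z)=az+O(1/z)$. This proves existence, uniqueness, linearity, and (a). For the rest we may assume that $a\neq0$.

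Let $N(\zeta)$ be the number of preimages of $\zeta$ under $f$. Since $f$ is univalent near $\infty$, covers a neighborhood of $\infty$, and has finite Dirichlet integral on bounded sets, we have $N-1\in L^1(\C)$. If $\psi\in C_c^\infty(\C)$ is real, then $\psi\circ f$ has bounded support, so by Lemma \ref{lemma:test} it may be used as a test function in \eqref{eq:slit}. Writing $\partial_1$ for the horizontal derivative, we get
\[
0=\int\nabla u\cdot\nabla(\psi\circ f)=\int(\partial_1\psi)(f)\,|f'|^2=\int N\,\partial_1\psi .
\]
Thus the integrable function $N-1$ does not depend on $\re\zeta$, and so it vanishes a.e. Since $f$ is open, it is injective. This proves (b).

Let $B$ be a disk on whose boundary $v$ has an absolutely continuous trace, with maximum $t$. Then $\theta=(v-t)_+\chi_B\in W^{1,2}(\C)$. By (F3), $u$ and $\theta$ are bounded on bounded sets, so Lemma \ref{lemma:test} allows us to use $u\theta$ as a test function. Since $\nabla u\cdot\nabla\theta=0$ a.e., we get $\int\theta|\nabla u|^2=0$, and hence $v\le t$ on $B\setminus E$. The minimum is treated in the same way. Thus, for $p\in\C$, $0<r<1$, and a.e.\ $s\in(r,1)$, the oscillation of $v$ on $B(p,r)\setminus E$ is at most the integral of $|\nabla v|$ over $\partial B(p,s)$. The Cauchy--Schwarz inequality and integration in $s$ give
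\[
\Bigl(\osc_{B(p,r)\setminus E}v\Bigr)^2\log\frac1r\le2\pi\int_{B(p,1)}|\nabla v|^2 .
\]
Together with (a), this proves (c).
\end{proof}

The maps $f_a^E$ need not extend continuously to $E$. The following lemma is the heart of the argument. It shows that we can make their discontinuities small by discarding part of $E$, while hardly changing the maps. We postpone its proof to Section \ref{section:thin}.

\begin{lemma}\label{lemma:thin}
For each $\varepsilon>0$ there exist compact sets $E_n\subset E$, $n\ge1$, such that for both $a=1$ and $a=i$ the oscillation of $f_a^{E_n}$ is at most $\varepsilon$ at every point, and
\[
\|(f_a^{E_n})'-(f_a^E)'\|_2\to0\quad\text{as }n\to\infty .
\]
\end{lemma}

Put $F_E=\frac12(f_1^E-if_i^E)$ and $H_E=\frac12(f_1^E+if_i^E)$. Then
\begin{equation}\label{eq:FH}
f_a^E=aF_E+\br aH_E,\qquad F_E(z)=z+O(1/z),\qquad H_E(z)=O(1/z).
\end{equation}

\begin{prop}\label{prop:area}
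We have $\sup\{|f(E)|:f\in\HH(E)\}\ge\|H_E'\|_2^2$.
\end{prop}

\begin{proof}
Consider the pairs $(f_1^{E'},f_i^{E'})$, restricted to $\Omega$, where $E'$ ranges over the compact subsets of $E$. Let $\mathcal X$ be the completion of this set with respect to the $L^2$-distance between derivatives. By (F3), the elements of $\mathcal X$ are pairs $(f_1,f_i)$ of holomorphic functions on $\Omega$, and convergence in $\mathcal X$ implies locally uniform convergence. For such a pair we define $F$ and $H$ as above, and set $f_a=aF+\br aH$. By Hurwitz's theorem, $f_a$ is univalent for all $a\ne0$.

For each $k$, the pairs with $\max\ell_{f_1}<1/k$ and $\max\ell_{f_i}<1/k$ form an open subset of $\mathcal X$, by (F1). This subset is dense, by Lemma \ref{lemma:thin} applied to the sets $E'$. By Baire's theorem there is a pair with $\ell_{f_1}\equiv\ell_{f_i}\equiv0$ and with $\|H'\|_2$ as close to $\|H_E'\|_2$ as we wish. It suffices to show that for this pair $F$ extends to an element of $\HH(E)$ with $|F(E)|\ge\|H'\|_2^2$.

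Fix $z_0\in\Omega$. For $z\in\Omega\setminus\{z_0\}$ we have $f_a(z)\ne f_a(z_0)$ whenever $|a|=1$. This means that $|F(z)-F(z_0)|\ne|H(z)-H(z_0)|$. The left side is the larger one near $\infty$, and $\Omega\setminus\{z_0\}$ is connected, so it is always the larger one. Hence $F$ is univalent. Since $\ell_F\equiv0$, it extends to an element of $\HH(E)$ by (F2).

If $\phi(z)=az+O(1/z)$ is univalent on $\Omega$ and $|a|=1$, then
\[
|\C\setminus\phi(\Omega)|=\lim_{R\to\infty}\Bigl(\pi R^2-\int_{B(0,R)}|\phi'|^2\Bigr).
\]
We apply this to $F$, $f_1$, and $f_i$. Since $|F'|^2+|H'|^2=\frac12(|f_1'|^2+|f_i'|^2)$, we obtain
\[
|F(E)|=\|H'\|_2^2+\tfrac12|\C\setminus f_1(\Omega)|+\tfrac12|\C\setminus f_i(\Omega)|\ge\|H'\|_2^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
Put $A(K)=\sup\{|f(K)|:f\in\HH(K)\}$, which is finite by \eqref{eq:bound}. For $f\in\HH(K)$ we have $A(f(K))=A(K)$, and $M(f(K))=M(K)$ by the conformal invariance of the Dirichlet integral.

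The inequality $A(K)\le\pi M(K)^2$ is proved as in \cite{AB50}. Let $f\in\HH(K)$ and $Y=f(K)$, with $|Y|>0$. The function $h=\mathcal C\chi_Y$ is continuous and holomorphic off $Y$. It satisfies $h'(\infty)=|Y|/\pi$ and $\int_{\C\setminus Y}|h'|^2\le\|\mathcal B\chi_Y\|_2^2=|Y|$. Hence $M(K)=M(Y)\ge\sqrt{|Y|/\pi}$.

For the reverse inequality, let $h$ be a competitor in the definition of $M(K)$. We have to show that $\pi|h'(\infty)|^2\le A(K)$.

Suppose first that $|K|=0$, and fix a disk $B_0\supset K$. Let $E\subset K$ be compact and totally disconnected. For $w\in\DD(E)$ we have $\nabla\re f_a^E\cdot\nabla w=2\re((f_a^E)'\,\db w)$. So by \eqref{eq:slit} and \eqref{eq:FH},
\[
\re\Bigl(a\int\bigl(F_E'\,\db w+\br{H_E'}\,\partial w\bigr)\Bigr)=0\quad\text{for all }a\in\C .
\]
Hence the integral vanishes, and by linearity it also vanishes for complex $w\in\DD(E)+i\DD(E)$. By Lemma \ref{lemma:slit}(a), $\|F_E'-1\|_2\le C$, with $C$ independent of $E$. By Proposition \ref{prop:area}, $\|H_E'\|_2^2\le A(E)\le A(K)$. Therefore
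\begin{equation}\label{eq:dbar}
\Bigl|\int\db w\Bigr|\le C\|\db w\|_2+\sqrt{A(K)}\,\|\partial w\|_2 .
\end{equation}
A union of two totally disconnected compact sets is totally disconnected. So Lemma \ref{lemma:dust}, applied to the real and imaginary parts, extends \eqref{eq:dbar} to all $w\in\DD(K)+i\DD(K)$. Take $w(z)=\chi(z/R)h(z)$, where $\chi\in C_c^\infty(\C)$ equals $1$ near $0$. For large $R$ we have $\int\db w=-\pi h'(\infty)$. As $R\to\infty$, we have $\|\db w\|_2\to0$ and $\|\partial w\|_2\to\|h'\|_2\le\sqrt\pi$. Thus $\pi|h'(\infty)|\le\sqrt{\pi A(K)}$, as desired.

If $K$ has empty interior, then Theorem \ref{theorem:zero} and the invariance of $A$ and $M$ reduce the claim to the case just treated.

If $K$ has interior points, let $(q_j)$ be a dense sequence in $\inter K$. We modify $h$ inductively. If $q_j$ lies in none of the closed disks $\br{B_l}$ chosen so far, we change the function continuously, by at most $2^{-j}$, so that it becomes constant on an open disk $B_j\ni q_j$. The change is made in a small neighborhood of $q_j$ that lies in $\inter K$ and misses the earlier closed disks. The limit function agrees with $h$ off $\inter K$ and is a competitor for $M(K')$, where $K'=K\setminus\bigcup_jB_j$. This compact set has empty interior, so $\pi|h'(\infty)|^2\le A(K')\le A(K)$.

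Finally, suppose that $K$ has empty interior. The value $0$ is attained by Theorem \ref{theorem:zero}. Let $f\in\HH(K)$ and $0<t<|f(K)|$. By Lemma \ref{lemma:reduce} there is a quasiconformal map $\phi\in\HH(f(K))$ with $|\phi(f(K))|<t$. Let $\mu$ be its Beltrami coefficient, and let $\phi_s\in\HH(f(K))$ be the principal solution for $s\mu$, $0\le s\le1$. By \eqref{eq:principal}, $D\phi_s-I$ depends continuously on $s$ in $L^2$, so $|\phi_s(f(K))|$ is continuous in $s$. It equals $t$ for some $s$.
\end{proof}

\section{Proof of Theorem \ref{theorem:positive} and of the corollaries}

\begin{proof}[Proof of Theorem \ref{theorem:positive}]
Suppose that $K$ is removable. Then $|K|=0$, since otherwise the principal solution for $\frac12\chi_K$ would be a non-trivial element of $\HH(K)$. Every homeomorphism of $\C$ that is conformal off $K$ is affine, so it maps $K$ to a set of area zero.

Conversely, let $\phi\in\HH(K)\setminus\{\id\}$. Then $\db\phi\ne0$ as a distribution. So there are a disk $B$, as small as we wish, and $\chi\in C_c^\infty(B)$ with $\int\phi\,\db\chi\ne0$. Consider Vitushkin's localization
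\[
h=\chi\phi-\mathcal C(\phi\,\db\chi).
\]
It is continuous and $\db h=\chi\,\db\phi$, so it is holomorphic off $K'=K\cap\br B$. Its Dirichlet integral off $K'$ is finite, because $\int_{B\setminus K}|\phi'|^2\le|\phi(B)|$ and $\mathcal B$ is bounded on $L^2$. Moreover, $h(\infty)=0$ and $h'(\infty)=-\frac1\pi\int\phi\,\db\chi\ne0$. Hence $M(K')>0$. Theorem \ref{theorem:main} gives $f\in\HH(K')\subset\HH(K)$ with $|f(K)|\ge|f(K')|>0$. By \eqref{eq:bound}, $\|f-\id\|_\infty\le C\diam B$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:welding}]
We may assume that the curve $\Gamma$ lies in $\C$. The curves that have the same welding as $\Gamma$ are exactly its images under homeomorphisms of $\widehat\C$ that are conformal off $\Gamma$. If $\Gamma$ is removable, these are M\"obius images. If not, then by Theorems \ref{theorem:positive} and \ref{theorem:zero} one of them has positive area and another has area zero. These two curves cannot both be M\"obius images of $\Gamma$.
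\end{proof}

For the second corollary we use the following result of \cite{OAI,Nta26}, which now has a short proof.

\begin{prop}\label{prop:sobolev}
If $K$ is removable, then $|K|=0$ and $\DD(K)\subset W^{1,2}(\C)$.
\end{prop}

\begin{proof}
We have already seen that $|K|=0$. Let $E\subset K$ be compact and totally disconnected. Proposition \ref{prop:area} gives $H_E=0$, that is, $f_i^E=if_1^E$. By Lemma \ref{lemma:slit}(c), both $\im f_1^E$ and $\re f_1^E=\im f_i^E$ lie in $W^{1,2}_\loc(\C)$. By Weyl's lemma $f_1^E$ is entire, so $f_a^E(z)=az$ for all $a$. Now \eqref{eq:slit} says that $\int\nabla w=0$ for all $w\in\DD(E)$. By Lemma \ref{lemma:dust} the same holds for all $w\in\DD(K)$. Applying this to $\varphi w$, with $\varphi\in C_c^\infty(\C)$, we see that $\nabla w$ is the distributional gradient of $w$ in $\C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:continua}]
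By Theorem \ref{theorem:positive}, it suffices to show that $K$ is non-removable. After a rotation, there is a closed horizontal strip $\Sigma$ such that uncountably many of the given continua meet both of its boundary lines. Passing to subcontinua, we obtain uncountably many disjoint continua $K_\alpha\subset K\cap\Sigma$ that join these lines. Let $x_\alpha$ be the abscissa of the leftmost point of $K_\alpha$ on the lower line. Let $L_\alpha$ be the component of $\Sigma\setminus K_\alpha$ that contains the left end of $\Sigma$; it does not contain the right end.

If $x_\beta<x_\alpha$, then $K_\beta\subset L_\alpha$. Also, $K_\beta$ separates $K_\alpha$ from the left end of $\Sigma$. Hence $\br{L_\beta}\subset L_\alpha$. The uncountable set $\{x_\alpha\}$ has a subset that is order isomorphic to $\mathbb Q\cap(0,1)$. We index the corresponding sets $L_r$ by these rationals and put
\[
w(z)=\inf(\{r:z\in L_r\}\cup\{1\}),\qquad z\in\Sigma .
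\]
As in the proof of Urysohn's lemma, $w$ is continuous. It equals $0$ at the left end and $1$ at the right end of $\Sigma$, and it is locally constant on $\Sigma\setminus K$. If $K$ were removable, then Proposition \ref{prop:sobolev}, applied to $\varphi w$ with $\varphi\in C_c^\infty(\inter\Sigma)$, would show that $w\in W^{1,2}_\loc(\inter\Sigma)$ and $\nabla w=0$ a.e. Then $w$ would be constant, a contradiction.
\end{proof}

\section{Proof of Lemma \ref{lemma:thin}}\label{section:thin}

We keep the notation $E$, $\Omega$, $B_0$ of Section \ref{section:main}. The plan is to divide $E$ into small pieces and to discard from each piece just enough to bring the oscillation down to $\varepsilon$. As the pieces become smaller, the discarded parts can accumulate only at points that the limit maps blow up to long slits. We then show that such points do not affect the condition \eqref{eq:slit}.

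We will use the following compactness property, which follows from Lemma \ref{lemma:slit}, (F3), and Hurwitz's theorem. Every sequence of compact sets $E_n\subset E$ has a subsequence along which, for all $a\in\C$, the maps $f_a^{E_n}$ converge locally uniformly on $\Omega$ to a map $f_a$, and $(f_a^{E_n})'-a\to f_a'-a$ weakly in $L^2$. The limit depends $\R$-linearly on $a$. For $a\ne0$, the map $f=f_a=u+iv$ satisfies
\begin{equation}\label{eq:limit}
\begin{gathered}
f\text{ is univalent on }\Omega,\qquad f(z)=az+O(1/z),\qquad\nabla u-\br a\in\GG(E),\\
v\text{ extends to a continuous function in }W^{1,2}_\loc(\C).
\end{gathered}
\end{equation}

\begin{lemma}\label{lemma:long}
Suppose that $f=u+iv$ satisfies \eqref{eq:limit} with $a\neq0$. Let $Z\subset E$ be a compact set such that $\int\nabla u\cdot\nabla\varphi=0$ for all $\varphi\in\DD(E)$ whose support is disjoint from $Z$. If $w\in\DD(E)$ and $\ell_f\ge c>0$ on $Z\cap\supp w$, then $\int\nabla u\cdot\nabla w=0$.
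\end{lemma}

\begin{proof}
Let $g$ be the extension of $f^{-1}$ from (F2), and put $\Omega'=f(\Omega)$. Since $v$ is continuous, for each $p\in E$ the fiber $g^{-1}(p)$ is a horizontal segment of length $\ell_f(p)$. The function $W=w\circ g$ is continuous, has compact support, and lies in $W^{1,2}(\Omega')$. Let $\omega$ be equal to $\partial_1W$ on $\Omega'$ and to $0$ elsewhere. By conformal invariance, $\int\nabla u\cdot\nabla w=\int\omega$.

Put $O=\C\setminus g^{-1}(Z)$ and let $\psi\in C_c^\infty(O)$ be real. Choose $\chi\in C_c^\infty(\C\setminus Z)$ equal to $1$ on the compact set $g(\supp\psi)$. By Lemma \ref{lemma:test}, the hypothesis on $Z$ applies to the functions $(\psi\circ f)\chi=\psi\circ f$ and $(\psi\circ f)\chi w=(\psi\circ f)w$. After a change of variables it reads
\[
\int_{\Omega'}\partial_1\psi=0,\qquad\int_{\Omega'}(W\partial_1\psi+\omega\psi)=0 .
\]
Thus $\partial_1\chi_{\Omega'}=0$ and $\partial_1(W\chi_{\Omega'})=\omega$ in the sense of distributions in $O$. For almost every horizontal line $\Lambda$, we have $\omega\in L^1(\Lambda)$ and the same identities hold on $\Lambda\cap O$. Fix such a line, and let $I$ be a component of $\Lambda\cap O$. If $\chi_{\Omega'}=1$ a.e.\ on $I$, then $W$ is locally absolutely continuous on $I$, with derivative $\omega$. Otherwise $\chi_{\Omega'}=0$ a.e.\ on $I$, so $I$ misses the open set $\Omega'$. Then $g(I)$ is a connected subset of $E$, hence a point. So $W$ is constant and $\omega=0$ on $I$, and the same conclusion holds.

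Outside $g^{-1}(\supp w)$ both $W$ and $\omega$ vanish. The remaining part of $\Lambda$ is $\Lambda\cap g^{-1}(Z\cap\supp w)$. It is a bounded union of disjoint segments of length at least $c$, so there are only finitely many of them. On each of them $W$ is constant and $\omega=0$. Since $W$ is continuous, it is absolutely continuous on all of $\Lambda$, with derivative $\omega$. As $W$ has compact support, the integral of $\omega$ over $\Lambda$ is zero. Fubini's theorem completes the proof.
\end{proof}

Fix a continuous injection $\tau\colon E\to(0,1)$; it exists because $E$ embeds in the Cantor set. Given a cover of $E$ by admissible regions $U_1,\dots,U_m$ with disjoint closures, and $s\in[0,1]^m$, define the compact set
\[
E(s)=\bigcup_{j=1}^m\{z\in E\cap U_j:\tau(z)\le s_j\}.
\]

\begin{lemma}\label{lemma:continuity}
For each $a\ne0$, the map $f_a^{E(s)}$ depends continuously on $s$, in the topology of locally uniform convergence on $\Omega$.
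\end{lemma}

\begin{proof}
Let $s^n\to s$ and $E_n=E(s^n)$. By compactness, we may assume that $f_a^{E_n}=u_n+iv_n$ converges to $u+iv$ as above. By uniqueness, it suffices to check that $u$ satisfies \eqref{eq:slit} for the set $E(s)$.

The set $P=\bigcup_j\{z\in E\cap U_j:\tau(z)=s_j\}$ is finite. If a compact set is disjoint from $P$, then its intersections with $E_n$ and with $E(s)$ coincide for large $n$. Since points have capacity zero, there are $\eta_k\in C_c^\infty(B_0)$, with $0\le\eta_k\le1$ and $\eta_k=1$ near $P$, such that $\eta_k\to0$ a.e.\ and $\|\nabla\eta_k\|_2\to0$.

Let $w\in\DD(E(s))$. For fixed $k$ and large $n$ we have $(1-\eta_k)w\in\DD(E_n)$, so $\int\nabla u_n\cdot\nabla((1-\eta_k)w)=0$. Letting $n\to\infty$ and then $k\to\infty$, we get $\int\nabla u\cdot\nabla w=0$.

Next, put $b_n=u_n-\re(az)$ and $b=u-\re(az)$. These functions are uniformly bounded, by (F3). Write
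\[
(1-\eta_k)b_n=(1-\chi_0)b_n+(\chi_0-\eta_k)b_n .
\]
The first term is smooth, is $O(1/|z|)$, and has gradient $O(1/|z|^2)$ at $\infty$, so its gradient lies in $\GG(\emptyset)$. By Lemma \ref{lemma:test}, the gradient of the second term is a limit of gradients of functions in $\DD(E_n)$ supported in $\supp(\chi_0-\eta_k)$. This support misses $P$, so for large $n$ these functions lie in $\DD(E(s))$. Hence $\nabla((1-\eta_k)b_n)\in\GG(E(s))$ for large $n$. Taking the weak limit as $n\to\infty$, and then the limit as $k\to\infty$, we get $\nabla b\in\GG(E(s))$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:thin}]
Fix $n$, and take a cover $U_1,\dots,U_m$ as above by regions of diameter less than $1/n$. By Lemma \ref{lemma:continuity}, the functions
\[
d_j(s)=\max_{a\in\{1,i\}}\diam f_a^{E(s)}(\partial U_j)
\]
are continuous on $[0,1]^m$. By Brouwer's theorem, the map of $[0,1]^m$ into itself with coordinates
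\[
\min\{1,\max\{0,s_j+\varepsilon-d_j(s)\}\},\qquad j=1,\dots,m,
\]
has a fixed point $s$. Put $E_n=E(s)$. If $d_j(s)>\varepsilon$, then $s_j=0$, so $E_n\cap U_j=\emptyset$. Thus each point of $E_n$ lies in a region $U_j$ with $d_j(s)\le\varepsilon$. By \eqref{eq:osc}, the oscillations of $f_1^{E_n}$ and $f_i^{E_n}$ are everywhere at most $\varepsilon$. On the other hand,
\begin{equation}\label{eq:full}
d_j(s)<\varepsilon\quad\text{implies}\quad s_j=1,\quad\text{and so}\quad E_n\cap U_j=E\cap U_j .
\end{equation}

Pass to a subsequence along which $f_a^{E_n}\to f_a$ for all $a$. We will show that $f_a=f_a^E$. Write $\ell_a=\ell_{f_a}$ and
\[
T_a(w)=\int\nabla\re f_a\cdot\nabla w,\qquad w\in\DD(E).
\]
This expression is $\R$-linear in $a$. Call an open set $O$ \textit{good} if $T_a(w)=0$ for all $a\in\C$ and all $w\in\DD(E)$ supported in $O$. By a smooth partition of unity, the union of all good sets is good. Let $Z$ be its complement. The set $\Omega$ is good, so $Z$ is a compact subset of $E$. We have to show that $Z=\emptyset$.

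First we claim that
\begin{equation}\label{eq:Z}
\max\{\ell_1(p),\ell_i(p)\}\ge\varepsilon\quad\text{for all }p\in Z .
\end{equation}
Suppose that this fails at $p$. For a small admissible region $U\ni p$ we then have $\diam f_a(\partial U)<\varepsilon$ for $a=1,i$. The same holds for $f_a^{E_n}$ when $n$ is large. Let $O\ni p$ be a disk with $\br O\subset U$. For large $n$, every region $U_j$ of the $n$-th cover that meets $O$ has its closure in $U$, and therefore satisfies $d_j(s)<\varepsilon$. By \eqref{eq:full}, $E_n\cap O=E\cap O$. Hence each $w\in\DD(E)$ supported in $O$ belongs to $\DD(E_n)$ for large $n$. Passing to the limit in \eqref{eq:slit}, we get $T_a(w)=0$ for all $a$. So $O$ is good and $p\notin Z$. This proves \eqref{eq:Z}.

A point of $Z$ might be blown up by only one of the maps $f_1$ and $f_i$, so we bring in a third direction. Since $f_{1+i}=f_1+f_i$, each of the numbers $\ell_1(p)$, $\ell_i(p)$, $\ell_{1+i}(p)$ is at most the sum of the other two. By \eqref{eq:Z}, at least two of them are at least $\varepsilon/2$ when $p\in Z$. Thus $Z$ is covered by the three sets
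\[
Z_{a,b}=\{p\in Z:\ell_a(p)\ge\varepsilon/2\text{ and }\ell_b(p)\ge\varepsilon/2\},\qquad a,b\in\{1,i,1+i\},\ a\ne b,
\]
which are closed by (F1). If $Z\ne\emptyset$, one of them has non-empty interior relative to $Z$. That is, there is an open set $O$ with $\emptyset\ne O\cap Z\subset Z_{a,b}$. Lemma \ref{lemma:long}, applied to $f_a$ and to $f_b$, gives $T_a(w)=T_b(w)=0$ for all $w\in\DD(E)$ supported in $O$. Since $a$ and $b$ span $\C$ over $\R$, the set $O$ is good. This contradicts $O\cap Z\ne\emptyset$.

Hence $Z=\emptyset$. So $f_a$ satisfies \eqref{eq:slit}, and $f_a=f_a^E$ by uniqueness. By Lemma \ref{lemma:slit}(a), this means that $\Pi_{E_n}V_a\to\Pi_EV_a$ weakly in $L^2$. Since $\GG(E_n)\subset\GG(E)$, we have $\|\Pi_{E_n}V_a\|_2\le\|\Pi_EV_a\|_2$, so the convergence is strong. The subsequence therefore has all the required properties.
\end{proof}

\end{document}
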